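\documentclass[11pt, a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[british]{babel}
\usepackage{appendix}
\usepackage{hyperref}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\ep}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Run}{\mathsf{Run}}

\title{Cycles with linearly many chords in graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A chord of a cycle is an edge outside the cycle that joins two of its vertices. In 1996, Chen, Erd\H{o}s and Staton asked how many edges force an $n$-vertex graph to contain a cycle with as many chords as vertices. Dragani\'c, Methuku, Munh\'a Correia and Sudakov proved that $O(n\log^8n)$ edges suffice, leaving open whether the answer is linear. We show that the answer is $n\,\alpha(n)^{\Theta(1)}$, where $\alpha$ is the inverse Ackermann function. In particular, it is not linear: for every $\ep>0$ there are graphs of arbitrarily large minimum degree in which every cycle of length $\ell$ has at most $\ep\ell$ chords. Our upper bound confirms a conjecture of Dragani\'c and Gir\~ao. It also shows that every regular graph of large constant degree does contain a cycle with as many chords as vertices.
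\end{abstract}

\section{Introduction}

For a cycle $C$ in a graph $G$, a \emph{chord} of $C$ is an edge of $G$ that joins two vertices of $C$ and is not an edge of $C$. Constant average degree forces cycles whose chords form intricate patterns. Bollob\'as \cite{B} proved that it forces two edge-disjoint cycles such that the vertex set of one contains that of the other. Chen, Erd\H{o}s and Staton \cite{CES} extended this to any fixed number of nested cycles. The cycles can even be chosen without geometric crossings, as was shown by Gil Fern\'andez, Kim, Kim and Liu \cite{GKKL} for two cycles and recently by Ai, Gutin and Hao \cite{AGH} in general.

In these results the outer cycle may be much longer than its number of chords. Let $g(n)$ be the maximum number of edges in an $n$-vertex graph in which every cycle has fewer chords than vertices. In 1996, Chen, Erd\H{o}s and Staton \cite{CES} studied this function and proved that $g(n)=O(n^{3/2})$. The main question about it is the following, which is Problem 642 in the collection \cite{Bloom} of problems of Erd\H{o}s.

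\begin{problem}\label{prob}
Is $g(n)=O(n)$?
\end{problem}

The best upper bound known to us is $g(n)=O(n\log^8n)$, obtained by Dragani\'c, Methuku, Munh\'a Correia and Sudakov \cite{DMMS} using random walks in expanders. Recently, Dragani\'c and Gir\~ao \cite{DG} showed that large constant minimum degree forces a cycle of some length $\ell$ with $\ell/\log^{O(1)}\ell$ chords. They expected that it also forces linearly many chords, and proposed the following intermediate step.

\begin{conjecture}[Conjecture 5.1 in \cite{DG}]\label{conj}
There is a constant $K$ such that every $n$-vertex graph with average degree at least $K\log\log n$ contains a cycle $C$ with at least $|C|/2$ chords.
\end{conjecture}

Our first theorem answers Problem \ref{prob} in the negative. Here $\alpha$ is the inverse Ackermann function, defined in Section \ref{subsec:ack}. It tends to infinity, but much more slowly than $\log^*n$.

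\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ with the following property. For every $\ep>0$ and all sufficiently large $n$, there is an $n$-vertex bipartite graph with average degree at least $c\,\alpha(n)/\log\alpha(n)$ in which every cycle $C$ has at most $\ep|C|$ chords.
\end{theorem}

By passing to a subgraph we can make the minimum degree large as well. Hence the number of chords in the theorem of \cite{DG} cannot be made linear. Our second theorem shows that the Ackermann function really belongs to the problem.

\begin{theorem}\label{thm:upper}
There is an absolute constant $K$ with the following property. For every integer $\kappa\ge2$, every graph with maximum degree $\Delta$ and average degree at least $(\kappa\,\alpha(\Delta))^K$ contains a cycle $C$ with at least $\kappa|C|$ chords.
\end{theorem}

This proves Conjecture \ref{conj} with much room to spare. It also implies that, for some $c>0$ and all large $d$, every $d$-regular graph contains a cycle $C$ with at least $d^{c}|C|$ chords. Together, the two theorems determine $g(n)$ up to a power of $\alpha(n)$. We do not determine the exponent.

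\begin{cor}
We have $g(n)=n\,\alpha(n)^{\Theta(1)}$.
\end{cor}

The proof of Theorem \ref{thm:upper} resembles an argument that Luan, Tang, Wang and Yang \cite{LTWY}, building on Liu and Montgomery \cite{LM}, used for balanced subdivisions of cliques. They collect many disjoint small gadgets greedily and then link them into a large one. The greedy search succeeds because the graph keeps its degree when the used vertices are deleted, unless a small set receives a large share of the edges. In \cite{LTWY} such a set ends the proof, by dependent random choice. Our gadgets are cycles, and such a set does not end the proof. Instead we restart the search inside it, and the nesting of these restarts produces $\alpha$. Unlike \cite{LM,LTWY}, we use no expanders.

The graphs in Theorem \ref{thm:lower} are subgraphs of a variant of the random graph of Pyber, R\"odl and Szemer\'edi \cite{PRS}. The recursion that selects their edges was suggested by the augmented trees of Alon, Kostochka, Reiniger, West and Zhu \cite{AKRWZ} and by the work of Hart and Sharir \cite{HS} on Davenport--Schinzel sequences.

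Section \ref{sec:prelim} reduces both theorems to three lemmas. The two lemmas behind the upper bound are proved in Section \ref{sec:upper}, using tools established in Section \ref{sec:tools}. Section \ref{sec:lower} contains the construction and can be read independently of Sections \ref{sec:upper} and \ref{sec:tools}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $|G|$, $e(G)$ and $d(G)$ for the number of vertices, the number of edges and the average degree of a graph $G$. In a multigraph, two parallel edges count as a cycle. Thus a nonempty multigraph with at least as many edges as vertices contains a cycle. We use the standard fact that every graph $G$ has a bipartite subgraph with minimum degree at least $d(G)/4$, and the following form of the Erd\H{o}s--Gallai theorem.

\begin{theorem}[\cite{EG}]\label{thm:EG}
For every integer $t\ge2$, every graph with average degree at least $t$ contains a cycle of length greater than $t$.
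\end{theorem}

\subsection{The Ackermann hierarchy}\label{subsec:ack}

For integers $x\ge0$ and $i\ge1$, define
\[
A_1(x)=2^x,\qquad A_{i+1}(0)=1,\qquad A_{i+1}(x+1)=A_i(A_{i+1}(x)).
\]
Thus $A_2(x)$ is a tower of $x$ twos. Let $\alpha(n)$ be the least $k\ge1$ with $A_k(k)>n$. We have $A_i(x)>x$, and $A_i(x)$ is increasing in $x$ and nondecreasing in $i$. Writing $A_i^{(y)}$ for the $y$-fold iterate of $A_i$, it follows that
\begin{equation}\label{eq:iterate}
A_i^{(y)}(x)\le A_i^{(y)}(A_{i+1}(x))=A_{i+1}(x+y).
\end{equation}

\subsection{Main results}

Theorem \ref{thm:lower} comes from the following lemma.

\begin{lemma}\label{lem:construction}
Let $0<\ep\le1$, let $r\ge1$ be an integer and let $p=\lceil\log_2(12r^2/\ep)\rceil$. There is a bipartite graph $G$ with $e(G)\ge r|G|/2$ and $\alpha(|G|)\le 2rp+8$ in which every cycle $C$ has at most $\ep|C|$ chords.
\end{lemma}

For Theorem \ref{thm:upper}, we first find a family of disjoint cycles whose vertex set spans many edges. We then repeatedly increase the average length of the cycles, with a summable loss of density, until a single cycle is dense. Only some of the edges will be counted.

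\begin{defn}[Marking]
An \emph{$r$-marking} of $G$ is a set of edges of $G$, called \emph{arcs}, each given one direction, such that every vertex is the tail of at most $r$ arcs. For a subgraph $F$ and a vertex set $H$, let $a(F,H)$ be the number of arcs with tail in $V(F)$ and head in $V(F)\cup H$. Let $a(F)=a(F,\emptyset)$.
\end{defn}

\begin{defn}[Cycle system]
A \emph{cycle system} is a nonempty $2$-regular subgraph $F$ of $G$, and $c(F)$ is its number of cycles. It is an \emph{$(L,\theta)$-system} if $c(F)\le|F|/L$ and $a(F)\ge\theta|F|$.
\end{defn}

In the next two lemmas, and throughout Sections \ref{sec:upper} and \ref{sec:tools}, $G$ is a graph with maximum degree $\Delta$, the numbers $r\ge4$ and $\lambda$ are integers, and
\begin{equation}\label{eq:parameters}
k=\alpha(\Delta),\qquad \lambda\ge2^{210}r^2k^2,\qquad L=\lambda^{200}.
\end{equation}
We often use \eqref{eq:parameters} to bound a constant multiple of $r^2$ or $k^2$ by $\lambda$.

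\begin{lemma}\label{lem:start}
If $d(G)\ge L^7$, then $G$ has an $r$-marking for which it contains an $(L,r/2-1/\lambda)$-system.
\end{lemma}

\begin{lemma}\label{lem:grow}
Suppose that $G$ has an $r$-marking and contains an $(L,\theta)$-system with $\theta\ge1$. Then $G$ contains a $((2\lambda)^{200},\theta-3/\lambda)$-system or a cycle $C$ with $a(C)\ge(\theta-3/\lambda)|C|$.
\end{lemma}

We now deduce the two theorems.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume that $\ep\le1$. Let $k=\alpha(n)$ and $r=\lfloor k/(10\log_2k)\rfloor$, and take $G$ and $p$ from Lemma \ref{lem:construction}. For large $n$ we have $p\le3\log_2k$, so $\alpha(|G|)\le2rp+8<\alpha(n)$ and hence $|G|<n$. Take $\lfloor n/|G|\rfloor$ disjoint copies of $G$ and add isolated vertices to reach $n$ vertices. This graph has at least $rn/4$ edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
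Let $k=\alpha(\Delta)$, $r=2\kappa+4$ and $\lambda_0=2^{210}r^2k^2$. Then $\lambda_0\le(\kappa k)^{216}$, so $d(G)\ge\lambda_0^{1400}$ if $K=10^6$. Apply Lemma \ref{lem:start} with $\lambda=\lambda_0$, and then apply Lemma \ref{lem:grow} with $\lambda=\lambda_0,2\lambda_0,4\lambda_0,\dots$ for as long as its first outcome holds. The value of $\theta$ always stays above $r/2-7/\lambda_0\ge\kappa+1$. There is no $(L,\theta)$-system with $L>|G|$, so the second outcome eventually occurs. The resulting cycle $C$ spans at least $(\kappa+1)|C|$ edges, so it has at least $\kappa|C|$ chords.
\end{proof}

\section{Proof of Lemmas \ref{lem:start} and \ref{lem:grow}}\label{sec:upper}

We begin with the operation used to modify a cycle system and the structures used to link cycles.

\subsection{Gadgets}

A \emph{segment} of a cycle system is a subpath of one of its cycles.

\begin{defn}[Switching]
Let $F$ be a cycle system. Let $S_1,\dots,S_q$, with $q\ge2$, be pairwise disjoint, each being a segment of $F$ or a single vertex outside $F$. Let $e_1,\dots,e_q$ be distinct edges of $G$ not in $F$, where $e_i$ joins $S_i$ to $S_{i+1}$ and indices are taken modulo $q$. Suppose that, whenever $S_i$ is a segment, $e_{i-1}$ and $e_i$ meet it in distinct vertices. To \emph{switch along} $S_1,\dots,S_q$, delete from each segment the edges and internal vertices of its subpath between these two vertices, and then add $e_1,\dots,e_q$.
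\end{defn}

The result of a switching is again a cycle system. The deletion breaks the affected cycles into paths, which we call \emph{pieces}. To control the number of new cycles we keep the segments far apart.

\begin{defn}[Spread set]
Give each vertex $v$ a weight $w(v)\ge1$, and let the weight of a subgraph be the total weight of its vertices. A set of disjoint segments is \emph{$M$-spread} if, for any two of them on the same cycle, both paths of the cycle lying strictly between them have weight at least $M$. We write
\[
\Psi(F)=\sum_{C}\max\{M,w(C)\},
\]
where the sum is over the cycles of $F$.
\end{defn}

Note that $Mc(F)\le\Psi(F)\le Mc(F)+w(F)$. Suppose that the segments used in a switching form an $M$-spread set. A cycle containing one of them leaves one piece, and a cycle containing several leaves pieces of weight at least $M$. Therefore
\begin{equation}\label{eq:pieces}
\sum_{\text{pieces }P}\max\{M,w(P)\}\le\sum_{\text{affected cycles }C}\max\{M,w(C)\}.
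\end{equation}

\begin{prop}\label{prop:spread}
Let $s$ and $M$ be positive integers such that $s$ divides $M$, and let $F$ be a cycle system whose vertices have weight at most $s$. Then $V(F)$ can be partitioned into segments of weight at most $2s$ with the following property. There is a random $M$-spread set of at most $\Psi(F)/M$ of these segments that contains each segment with probability at least $s/(6M)$, the choices on different cycles being independent.
\end{prop}

\begin{proof}
Walk around a cycle $C$ and close the current segment as soon as its weight reaches $s$. This gives segments of weight at most $2s$, all but at most one of weight at least $s$. Index them cyclically by $\mathbb{Z}_m$. Let $z=M/s+2$ and $b=\max\{1,\lfloor m/z\rfloor\}$. Choose $i\in\mathbb{Z}_m$ uniformly, and select the segments $i,i+z,\dots,i+(b-1)z$. Each segment is selected with probability $b/m\ge1/(2z)\ge s/(6M)$. If $b\ge2$, then each of the $b$ gaps between selected segments has weight at least $(z-2)s=M$. So the selection is $M$-spread and $bM\le\max\{M,w(C)\}$. Do this independently on every cycle.
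\end{proof}

The last gadget is defined abstractly, since we use it in two settings.

\begin{defn}[Necklace]
Let $\cF$ be a finite set of \emph{beads} and let $V$ be a finite set. Each bead $u$ has a set $N(u)\subseteq V$ of \emph{ports}. We are given a collection of \emph{necklaces}, each consisting of a nonempty set of beads and equally many elements of $V$, called its \emph{hubs}. A \emph{packing} is a set of necklaces, no two of which share a bead or a hub. The collection is \emph{$(\delta,\Lambda)$-robust} if, for every $Y\subseteq V$, every nonempty set of at least $|Y|/\Lambda$ beads, each with more than $\delta$ ports in $Y$, includes the beads of a necklace whose hubs lie in $Y$.
\end{defn}

The next proposition is immediate from the definition.

\begin{prop}\label{prop:maximal}
Suppose that the necklaces are $(\delta,\Lambda)$-robust. Let $\cG\subseteq\cF$ and $Y\subseteq V$. Take a maximal packing with beads in $\cG$ and hubs in $Y$, and let $Y'$ be its set of hubs. Then at most $|Y\setminus Y'|/\Lambda$ beads of $\cG$ outside the packing have more than $\delta$ ports in $Y\setminus Y'$.
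\end{prop}

\subsection{Proof of Lemmas \ref{lem:start} and \ref{lem:grow}}

Here is an outline. Given an $(L,\theta)$-system, we use the arcs between vertices of low degree to merge its cycles for as long as possible (Lemma \ref{lem:merge}). If this does not make the cycles much longer, we are left with cycles whose arcs are essentially chords or lead to a small set of vertices of high degree. We then keep only some of these cycles and link them into necklaces (Lemma \ref{lem:link}). The difficulty is to choose them so that their arcs still lead to few vertices, and this is solved by Lemma \ref{lem:pack}. Finally, we insert those few vertices into the cycles (Lemma \ref{lem:absorb}).

The first tool is the only one in which the Ackermann function plays a role.

\begin{lemma}\label{lem:pack}
Let $T,\delta\ge1$ be integers. Suppose that the necklaces are $(\delta,1)$-robust, that each element of $V$ is a port of at most $\Delta$ beads, and that $\cF$ is nonempty with $|\cF|\ge3k^2T^2|V|$. Then one of the following holds.
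\begin{itemize}
\item[\rm(i)] Some bead has at most $\delta$ ports.
\item[\rm(ii)] There are a packing with $q\ge1$ beads and a set $X\subseteq V$ with $|X|\le q/T$ such that every bead of the packing has at most $(k+T^2)\delta$ ports that are neither in $X$ nor hubs of the packing.
\end{itemize}
\end{lemma}

In the other three tools, $G$ is equipped with an $r$-marking. The following one adds a small set of vertices to a cycle system and creates very few new cycles.

\begin{lemma}\label{lem:absorb}
Let $F$ be a cycle system and let $H\subseteq V(G)$. Suppose that $c(F)$ and $|H|$ are at most $\lambda^{60}|F|/L$, and that $a(F,H)\ge\theta|F|$ with $\theta\ge0$. Then there is a cycle system $F'$ with
\[
|F'|\ge|F|/2,\qquad c(F')\le c(F)+\frac{|F|}{\lambda^5L},\qquad a(F')\ge(\theta-1/\lambda)|F'|.
\]
\end{lemma}

The next tool either lengthens the cycles or makes them independent of each other.

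\begin{lemma}\label{lem:merge}
If $G$ contains an $(L,\theta)$-system with $\theta\ge1$, then one of the following holds.
\begin{itemize}
\item[\rm(i)] There are a cycle system $F^*$ and a vertex set $H^*$ with $c(F^*)\le|F^*|/(\lambda L)$, $|H^*|\le\lambda^{23}|F^*|/L$ and $a(F^*,H^*)\ge(\theta-1/\lambda)|F^*|$.
\item[\rm(ii)] There are a nonempty family $\cF$ of disjoint cycles and a vertex set $H$ disjoint from them such that $|H|\le\lambda^{29}|\cF|$ and every $C\in\cF$ satisfies $L/\lambda^4\le|C|\le\lambda^4L$ and $a(C,H)\ge(\theta-1/\lambda)|C|$.
\end{itemize}
\end{lemma}

The last tool deals with the second outcome.

\begin{lemma}\label{lem:link}
Let $\theta\ge1/2$. Let $\cF$ be a nonempty family of disjoint cycles and let $H$ be a vertex set disjoint from them with $|H|\le\lambda^{29}|\cF|$. Suppose that every $C\in\cF$ satisfies $|C|\ge L/\lambda^4$ and $a(C,H)\ge\theta|C|$. Then there are a cycle system $F^*$ and a vertex set $H^*$ with
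\[
|H^*|\le\lambda^{60}|F^*|/L,\qquad a(F^*,H^*)\ge(\theta-1/\lambda)|F^*|,
\]
such that $F^*\in\cF$ or $c(F^*)\le2|F^*|/(\lambda L)$.
\end{lemma}

With these tools the two lemmas follow quickly.

\begin{proof}[Proof of Lemma~\ref{lem:start}]
Let $T=\delta=4L$, so that $d(G)\ge100T^6$. Take a bipartite subgraph with minimum degree at least $25T^6$ and parts $U$ and $W$, where $|U|\ge|W|$. Put each vertex of $W$ into a set $V$ independently with probability $1/(4T^3)$. Let $\cF$ be the set of vertices of $U$ with at least $3T^3$ neighbours in $V$. By Chebyshev's inequality, each vertex of $U$ lies in $\cF$ with probability at least $9/10$. By Markov's inequality, with positive probability we have both $|\cF|\ge|U|/2$ and $|V|\le|W|/(2T^3)$. Fix such an outcome. Then $|\cF|\ge T^3|V|\ge3k^2T^2|V|$.

Regard the vertices of $\cF$ as beads, whose ports are their neighbours in $V$. A necklace consists of the vertices of a cycle of length greater than $4L$ that alternates between $\cF$ and $V$. If $m\ge|Y|$ beads each have more than $\delta$ ports in $Y$, where $m\ge1$, then they form with $Y$ a bipartite graph of average degree more than $\delta$. So the necklaces are $(\delta,1)$-robust by Theorem \ref{thm:EG}.

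Every bead has more than $\delta$ ports, so Lemma \ref{lem:pack} gives a packing with $q$ beads and a set $X$ as in (ii). The cycles of the packing form a cycle system $F$ with $|F|=2q$ and $c(F)\le|F|/(4L)$, and $|X|\le|F|/L$. Each bead of $F$ has at least $3T^3-(k+T^2)T\ge r$ ports in $V(F)\cup X$. Direct $r$ of the corresponding edges away from each such bead. This is an $r$-marking with $a(F,X)=r|F|/2$. Lemma \ref{lem:absorb} now gives a cycle system $F'$ with $c(F')\le|F|/(2L)\le|F'|/L$ and $a(F')\ge(r/2-1/\lambda)|F'|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:grow}]
Apply Lemma \ref{lem:merge}, followed by Lemma \ref{lem:link} if outcome (ii) holds. We obtain a cycle system $F^*$ and a set $H^*$ with $|H^*|\le\lambda^{60}|F^*|/L$ and $a(F^*,H^*)\ge(\theta-2/\lambda)|F^*|$. Moreover, either $c(F^*)\le2|F^*|/(\lambda L)$, or $F^*$ is a single cycle with $L/\lambda^4\le|F^*|\le\lambda^4L$. In both cases Lemma \ref{lem:absorb} applies and gives a cycle system $F'$ with $a(F')\ge(\theta-3/\lambda)|F'|$. In the first case,
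\[
c(F')\le\frac{3|F^*|}{\lambda L}\le\frac{6|F'|}{\lambda L}\le\frac{|F'|}{(2\lambda)^{200}}.
\]
In the second case $c(F')\le1+1/\lambda$, so $F'$ is a single cycle.
\end{proof}

\section{Proof of main tools}\label{sec:tools}

\subsection{Packing necklaces}

If a maximal packing is small, then its hubs capture nearly all ports of nearly all beads, and we can search again among these hubs. Each such restriction loses $\delta$ ports per bead, so we cannot afford many of them. However, once a very small set is known to capture the ports, every maximal packing must be small, including one that uses an earlier and larger set of hubs. Returning to that earlier set cancels the accumulated loss.

\begin{proof}[Proof of Lemma~\ref{lem:pack}]
Assume that (ii) fails. We may also assume that $V\ne\emptyset$, as otherwise (i) holds. For $\cG\subseteq\cF$ and $Y\subseteq V$, call $(\cG,Y)$ a \emph{$j$-pair} if every bead of $\cG$ has at most $j\delta$ ports outside $Y$.

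We \emph{refresh} a $j$-pair $(\cG,Y)$ as follows. Take a maximal packing with beads in $\cG$ and hubs in $Y$, and let $Y'$ be its set of hubs. Discard from $\cG$ the beads of the packing and all beads with more than $\delta$ ports in $Y\setminus Y'$. This gives a $(j+1)$-pair $(\cG',Y')$. By Proposition \ref{prop:maximal}, at most $|Y'|+|Y\setminus Y'|=|Y|$ beads are discarded. Furthermore,
\begin{equation}\label{eq:refresh}
|Y'|\le T|Z\setminus Y'|\quad\text{whenever $(\cG,Z)$ is a $(k+T^2)$-pair,}
\end{equation}
since otherwise the packing and $X=Z\setminus Y'$ satisfy (ii).

If $j\le k+T^2$, we can take $Z=Y$ in \eqref{eq:refresh} to get $|Y'|\le\frac{T}{T+1}|Y|$. Note that $(\frac{T}{T+1})^{T^2}\le2^{-T}\le\frac1{2T}$. So $T^2$ successive refreshes give the following.
\begin{itemize}
\item[$\mathbf{A}$] Any $k$-pair $(\cG,Y)$ can be turned into a $(k+T^2)$-pair $(\cG',Z)$ with $|Z|\le|Y|/(2T)$ by discarding at most $T^2|Y|$ beads.
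\end{itemize}

\begin{claim}\label{claim:ack}
Let $i\ge1$, $m\ge0$ and $0\le j\le k-i$. Any $j$-pair $(\cG,Y)$ can be turned into a $(j+1)$-pair $(\cG',Y')$ with $|Y'|\le|Y|/A_i(m)$ by discarding at most $2imT^2|Y|$ beads.
\end{claim}

\begin{proof}
We use induction on $i$ and, for fixed $i$, on $m$. The case $m=0$ is trivial. Let $m\ge1$ and $b=A_i(m-1)$. The case $m-1$ gives a $(j+1)$-pair $(\cG_1,Y_1)$ with $|Y_1|\le|Y|/b$.

If $i=1$, let $(\cG_2,Y_2)=(\cG_1,Y_1)$. If $i>1$, apply the claim to $(\cG_1,Y_1)$ with $(i-1,b,j+1)$ in place of $(i,m,j)$. This gives a $(j+2)$-pair $(\cG_2,Y_2)$ with $|Y_2|\le|Y_1|/A_{i-1}(b)\le|Y|/A_i(m)$, and it discards at most $2(i-1)bT^2|Y_1|\le2(i-1)T^2|Y|$ beads. In both cases $(\cG_2,Y_2)$ is a $k$-pair and
\[
|Y_2|\le2|Y|/A_i(m)\le|Y|.
\]

By $\mathbf{A}$, after discarding at most $T^2|Y|$ more beads we obtain a $(k+T^2)$-pair $(\cG_3,Z)$ with $|Z|\le|Y|/(TA_i(m))$. As $\cG_3\subseteq\cG$, the pair $(\cG_3,Y)$ is still a $j$-pair. Refresh it, discarding at most $|Y|$ beads. The result is a $(j+1)$-pair $(\cG',Y')$, and $|Y'|\le T|Z|\le|Y|/A_i(m)$ by \eqref{eq:refresh}. In passing from $\cG_1$ to $\cG'$ we discarded at most $2iT^2|Y|$ beads, which completes the induction.
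\end{proof}

Apply Claim \ref{claim:ack} to the $0$-pair $(\cF,V)$ with $i=m=k$. We get a $1$-pair $(\cG',Y')$ with $|\cG'|\ge|\cF|-2k^2T^2|V|\ge|V|$ and $|Y'|\le|V|/A_k(k)$. Since $A_k(k)>\Delta$, at most $\Delta|Y'|<|V|$ beads have a port in $Y'$. So some bead of $\cG'$ has no port in $Y'$. It has at most $\delta$ ports in total, and (i) holds.
\end{proof}

\subsection{Absorbing vertices}

\begin{proof}[Proof of Lemma~\ref{lem:absorb}]
We may assume that $H$ is disjoint from $F$. Let $N=|F|$, and let $\cE$ be the set of arcs counted by $a(F,H)$, so that $\theta N\le|\cE|\le rN$. Give every vertex weight $1$, and let $M=\lambda^6L$ and $s=L/\lambda^{70}$. Call a segment \emph{cheap} if it has at most $2s$ vertices and is incident with at most $L/\lambda^{65}$ arcs of $\cE$.

Starting from $F$, repeat the following for as long as possible: for some $q\ge1$, switch along $q$ cheap segments forming an $M$-spread set and $q$ vertices of $H$ that have not been used before. Let $F'$ be the final cycle system, and let $H'$ be the set of vertices of $H$ that were never used.

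At most $|H|$ segments are used in total. So at most $2s|H|\le N/2$ vertices are deleted, and they are incident with at most $|H|L/\lambda^{65}\le N/\lambda^5$ arcs of $\cE$. Every new cycle consists of at least one piece and some added vertices. By \eqref{eq:pieces}, each switching therefore increases $\Psi$ by at most $q$, and
\begin{equation}\label{eq:absorb}
c(F')\le\frac{\Psi(F')}{M}\le\frac{\Psi(F)+|H|}{M}\le c(F)+\frac{2N}{M}\le c(F)+\frac{N}{\lambda^5L}.
\end{equation}

\begin{claim}\label{claim:left}
At most $N/\lambda^2$ arcs of $\cE$ go from $V(F')$ to $H'$.
\end{claim}

\begin{proof}
Suppose not, and apply Proposition \ref{prop:spread} to $F'$. At most $2rN\lambda^{65}/L$ segments of the partition are not cheap, and they contain the tails of at most
\[
2sr\cdot2rN\lambda^{65}/L=4r^2N/\lambda^5\le N/(2\lambda^2)
\]
arcs. So at least $N/(2r\lambda^2)$ vertices in cheap segments are tails of arcs to $H'$. Choose one such arc at each of these vertices. Each segment is selected with probability at least $1/(6\lambda^{76})$. Hence, for some outcome, at least $N/\lambda^{79}$ chosen arcs have their tail in a selected segment.

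These arcs form a bipartite multigraph between the selected cheap segments and $H'$. By \eqref{eq:absorb}, it has at most $\Psi(F')/M+|H|\le3N/\lambda^{140}$ vertices, so it contains a cycle. The chosen arcs have distinct tails, so this cycle gives one more switching, a contradiction.
\end{proof}

An arc of $\cE$ that does not lie within $V(F')$ has a deleted end or goes from $V(F')$ to $H'$. Since $N/2\le|F'|\le N+|H|$ and $\theta\le r$, Claim \ref{claim:left} gives
\[
a(F')\ge\theta N-2N/\lambda^2\ge\theta|F'|-r|H|-2N/\lambda^2\ge(\theta-1/\lambda)|F'|.\qedhere
\]
\end{proof}

\subsection{Merging cycles}

\begin{proof}[Proof of Lemma~\ref{lem:merge}]
Let $F$ be an $(L,\theta)$-system, let $N=|F|$, and let $\cE$ be the set of arcs within $V(F)$. For $v\in V(F)$, let $\deg(v)$ be the number of arcs of $\cE$ incident with $v$. Call $v$ \emph{heavy} if $\deg(v)\ge L/\lambda^{20}$, and \emph{light} otherwise. The set $H^*$ of heavy vertices satisfies
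\[
|H^*|\le2rN\lambda^{20}/L\le\lambda^{21}N/L.
\]
Let $w(v)=r$ if $v$ is heavy and $w(v)=r+\deg(v)$ if $v$ is light. Let $M=\lambda^4L$ and $s=L/\lambda^3$. Then every weight is at most $s$, $w(F)\le3rN$ and $\Psi(F)\le2MN/L$.

We modify $F$ by switchings, keeping $\cE$ and $w$ fixed. Call a cycle \emph{small} if its weight is at most $M/2$. Call an arc \emph{crossing} if its ends are light and lie on two different cycles of the current system, at least one of which is small.

\begin{claim}\label{claim:merge}
If the current system satisfies $\Psi\le2MN/L$ and has more than $N/\lambda^2$ crossing arcs, then for some $q\ge2$ there is a switching along $q$ segments, each of weight at most $2s$, that decreases $\Psi$ by at least $qM/4$.
\end{claim}

\begin{proof}
The ends of crossing arcs are light, so these arcs contain a matching of size at least $\lambda^{18}N/(2L)$. Apply Proposition \ref{prop:spread}. Each arc of the matching has both ends in selected segments with probability at least $1/(36\lambda^{14})$. So, for some outcome, at least $\lambda^4N/(72L)$ of these arcs join selected segments, while at most $2N/L$ segments are selected. The resulting loopless multigraph on the selected segments has a cycle, say of length $q$. Its arcs form a matching, so we can switch along it.

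Every added edge meets a small cycle, so at least $q/2$ of the segments lie on small cycles. Each of these cycles contains only one selected segment and leaves one piece of weight at most $M/2$. Every added edge joins two different old cycles, so each new cycle $C'$ consists of $b\ge2$ pieces. If $b'$ of them have weight at most $M/2$, then
\[
\sum_{\text{pieces }P\subseteq C'}\max\{M,w(P)\}-\max\{M,w(C')\}\ge b'M/2.
\]
Indeed, if $w(C')\ge M$, the left side equals $\sum_P\max\{M-w(P),0\}$. Otherwise it equals $(b-1)M\ge bM/2$. Summing over the new cycles and using \eqref{eq:pieces} proves the claim.
\end{proof}

Apply Claim \ref{claim:merge} until at most $N/\lambda^2$ arcs are crossing, and let $F_1$ be the resulting system. Then $c(F_1)\le2N/L$. At most $8N/L$ segments were used, so the deleted vertices have total weight at most $16N/\lambda^3$.

Call an arc of $\cE$ \emph{useful} if its tail lies on $F_1$ and at least one of the following holds: its head is heavy, its ends lie on the same cycle of $F_1$, or both ends lie on cycles of $F_1$ that are not small. Any other arc of $\cE$ has a deleted tail, has a deleted light head, has a heavy tail, or is crossing. So at most $16N/\lambda^3+r|H^*|+N/\lambda^2\le2N/\lambda^2$ arcs of $\cE$ are not useful.

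For a cycle $C$ of $F_1$, let $u(C)$ be the number of useful arcs with tail on $C$, minus $(\theta-1/\lambda)|C|$. Then $u(C)\le r|C|$. As $|F_1|\le N$, we have
\[
\sum_Cu(C)\ge\theta N-2N/\lambda^2-(\theta-1/\lambda)N\ge N/(2\lambda).
\]

Suppose first that the cycles that are not small contribute at least $N/(4\lambda)$ to this sum, and let $F^*$ be their union. Then $a(F^*,H^*)\ge(\theta-1/\lambda)|F^*|$ and $|F^*|\ge N/(4r\lambda)\ge N/\lambda^2$. Hence $c(F^*)\le6rN/M\le|F^*|/(\lambda L)$ and $|H^*|\le\lambda^{23}|F^*|/L$, so (i) holds.

Otherwise the small cycles contribute at least $N/(4\lambda)$. Keep each small cycle independently with probability $1/\lambda^2$, and let $H$ be the set of heavy vertices lying on no kept cycle. For a kept cycle $C$, let $u'(C)=a(C,H)-(\theta-1/\lambda)|C|$. A useful arc with tail on $C$ is counted by $a(C,H)$ unless its head lies on another kept cycle. So the expected sum of $u'$ over the kept cycles is at least
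\[
\frac1{\lambda^2}\left(\frac N{4\lambda}-\frac{rN}{\lambda^2}\right)\ge\frac N{8\lambda^3}.
\]
Fix an outcome with at least this sum. Cycles of length less than $L/\lambda^4$ contribute at most $2rN/\lambda^4\le N/(16\lambda^3)$ to it. Let $\cF$ consist of the kept cycles $C$ with $|C|\ge L/\lambda^4$ and $u'(C)\ge0$. Their total length is at least $N/(16r\lambda^3)\ge N/\lambda^4$, and each has length at most $M=\lambda^4L$. Thus $|\cF|\ge N/(\lambda^8L)$ and $|H|\le\lambda^{29}|\cF|$, so (ii) holds.
\end{proof}

\subsection{Linking cycles through hubs}

\begin{proof}[Proof of Lemma~\ref{lem:link}]
Partition each $C\in\cF$ into $\lambda^{10}$ segments with at most $2|C|/\lambda^{10}$ vertices each. Call such a segment \emph{cheap} if it is incident with at most $|C|/\lambda^5$ of the arcs whose tail lies on $C$. At most $2r\lambda^5$ segments of $C$ are not cheap, and they contain the tails of at most $4r^2|C|/\lambda^5\le|C|/\lambda^4$ arcs.

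Regard the cycles of $\cF$ as beads. Let $N(C)$ be the set of vertices of $H$ that receive an arc from a cheap segment of $C$. Each vertex of $H$ is a port of at most $\Delta$ beads, and
\begin{equation}\label{eq:ports}
a(C,N(C))\ge(\theta-1/\lambda^4)|C|.
\end{equation}
A necklace consists of $b\ge\lambda^5$ distinct beads $C_1,\dots,C_b$ and distinct hubs $h_1,\dots,h_b\in H$ such that, for each $i$ modulo $b$, two distinct vertices of one cheap segment of $C_i$ send arcs to $h_{i-1}$ and $h_i$, respectively. Switching along these segments and hubs turns the necklace into a single cycle. Let $\delta=\lambda^{47}$.

\begin{claim}
The necklaces are $(\delta,\lambda^{30})$-robust.
\end{claim}

\begin{proof}
Consider $m\ge1$ beads, each with more than $\delta$ ports in a set $Y$ with $|Y|\le\lambda^{30}m$. Each bead has a cheap segment that sends arcs to at least $\lambda^{37}$ vertices of $Y$. These arcs include a matching of size at least $\lambda^{37}/r$. Join the bead to the heads of this matching. We obtain a simple bipartite graph with at most $2\lambda^{30}m$ vertices and at least $\lambda^{37}m/r$ edges. By Theorem \ref{thm:EG} it has a cycle of length at least $2\lambda^5$, and this cycle gives a necklace.
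\end{proof}

\begin{claim}\label{claim:few}
There is a nonempty family $\cF^*\subseteq\cF$, which is either a single bead or the set of beads of a packing, such that $\bigl|\bigcup_{C\in\cF^*}N(C)\bigr|\le\lambda^{48}|\cF^*|$.
\end{claim}

\begin{proof}
Take a maximal packing and let $Y$ be its set of hubs. If $|Y|>|H|/\lambda^{30}$, then its beads form the required family. So assume that $|Y|\le|H|/\lambda^{30}\le|\cF|/\lambda$. Let $\cG$ be the set of beads with at most $\delta$ ports outside $Y$. By Proposition \ref{prop:maximal},
\[
|\cG|\ge|\cF|-2|H|/\lambda^{30}\ge|\cF|/2\ge3k^2|Y|.
\]
Apply Lemma \ref{lem:pack} with $T=1$ to the beads in $\cG$, their ports in $Y$, and the necklaces with beads in $\cG$ and hubs in $Y$. In outcome (i), some bead has at most $2\delta$ ports in $H$. In outcome (ii), we get a packing of $q\ge1$ beads that together have at most $2q+(k+2)\delta q\le\lambda^{48}q$ ports in $H$.
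\end{proof}

Let $q=|\cF^*|$, let $N_0\ge qL/\lambda^4$ be the total length of the cycles in $\cF^*$, and let $H^*=\bigcup_{C\in\cF^*}N(C)$. If $\cF^*$ is a single bead, let $F^*$ be this cycle. Otherwise, obtain $F^*$ by turning each necklace of the packing into a cycle.

Each $C\in\cF^*$ loses vertices from at most one cheap segment. Hence $N_0/2\le|F^*|\le N_0+q$, and \eqref{eq:ports} gives
\[
a(F^*,H^*)\ge(\theta-2/\lambda^4)N_0\ge(\theta-1/\lambda)(N_0+q)\ge(\theta-1/\lambda)|F^*|,
\]
where we used $\theta q\le rq\le N_0/\lambda^2$. Also $|H^*|\le\lambda^{48}q\le\lambda^{60}|F^*|/L$. Finally, if $\cF^*$ comes from a packing, then $c(F^*)\le q/\lambda^5\le2|F^*|/(\lambda L)$.
\end{proof}

\section{Proof of Lemma \ref{lem:construction}}\label{sec:lower}

The graph will be built in time steps, and vertices added at later times will be far fewer and have far larger degree. For any given cycle there is a critical time $s$. The edges added before time $s$ cannot give the cycle many chords, because the graph they form is sparse on sets of that size. The later edges could give many chords. We prevent this by ensuring that, at every time, a short path contains few vertices that are still waiting for edges.

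\subsection{Constructing the graph}

Let $\eta=\ep/2$ and $R=2^p$, so that $R\ge6r^2/\eta$. Put
\[
S=A_{2rp+3}(R),\qquad f_t=A_2(t),\qquad n=f_{S+2}.
\]
In particular $f_{t+1}=2^{f_t}$. A \emph{time} is an integer $t$ with $R<t\le S$. By Lemma \ref{lem:host} in the appendix, there is a bipartite graph $\Gamma$ with parts $B$ and $H_{R+1}\cup\dots\cup H_S$, where $|B|=n$, that has the following properties.
\begin{itemize}
\item[$\mathbf{B1}$] For every time $t$, each vertex of $B$ has exactly one neighbour in $H_t$, and each vertex of $H_t$ has degree $f_t$.
\item[$\mathbf{B2}$] For every time $s$, any $x\le n/\sqrt{f_{s+1}}$ vertices of $B\cup\bigcup_{t\le s}H_t$ span at most $(1+\eta)x$ edges.
\end{itemize}
We call the vertices of $B$ \emph{points}. The vertices of $H_t$ are the \emph{hubs of time $t$}, and their edges also have time $t$. By $\mathbf{B1}$, at most $2n/f_{s+1}$ hubs have time greater than $s$, and $|\Gamma|\le2n$.

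We build a spanning subgraph $G$ of $\Gamma$, starting with no edges and with a clock set to $R$. A set of points is \emph{$\rho$-separated} if any two of them are at distance at least $\rho$ in the current graph. Every set of points is $2$-separated. The procedure $\Run(X,j,i)$, where $0\le j\le r$ and $1\le i\le p$, is called on a nonempty $2^i$-separated set $X$ of points, all of current degree $j$. It acts as follows.
\begin{itemize}
\item[$\mathbf{C1}$] If $j=r$, do nothing.
\item[$\mathbf{C2}$] If $j<r$ and $i=p$, advance the clock by one, say to $t$, and join every point of $X$ to its $\Gamma$-neighbour in $H_t$. Then call $\Run(X,j+1,1)$.
\item[$\mathbf{C3}$] If $j<r$ and $i<p$, partition $X$ into as few sets $Y_1,\dots,Y_m$ as possible that are $R$-separated in the current graph. Then call $\Run(Y_1,j,i+1),\dots,\Run(Y_m,j,i+1)$, one after another.
\end{itemize}
A call on $X$ adds edges only between points of $X$ and previously unused hubs, and it ends with every point of $X$ having degree $r$. Let $G$ be the graph produced by $\Run(B,0,p)$. The next two claims show that $G$ is well defined.

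\begin{claim}
In $\mathbf{C3}$, each set $Y_b$ is $2^{i+1}$-separated when its turn comes.
\end{claim}

\begin{proof}
Call an edge \emph{new} if it was added after the partition was chosen, and consider a path between two points of $Y_b$. If it has no new edge, its length is at least $R\ge2^{i+1}$. Otherwise, follow the path from either end up to the first new edge. All edges at the hub of a new edge are new, so we stop at a point of $Y_1\cup\dots\cup Y_{b-1}$. As $X$ was $2^i$-separated, we have followed at least $2^i$ edges from each end.
\end{proof}

Define the \emph{height} of $\Run(X,j,i)$ to be $(r-j)p-i+1$. The initial call has height at most $rp$. Each call makes only calls of height one less, and a call of height $0$ does nothing.

\begin{claim}
A call of height $h$ that starts with the clock at $t$ ends with the clock at most $A_{2h+3}(t)$. In particular, the clock never exceeds $S$.
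\end{claim}

\begin{proof}
This is clear for $h=0$, so let $h\ge1$. When the call starts, the graph has maximum degree at most $f_t$. So each point has fewer than $f_t^R$ other points at distance less than $R$. Since $R\le t\le\log_2f_t$, greedy colouring shows that $m\le f_t^R\le f_{t+1}$ in $\mathbf{C3}$. Thus the call advances the clock at most once itself and makes at most $f_{t+1}$ calls of height $h-1$.

As $t\ge5$, we have $t+1+f_{t+1}\le A_2(t+2)\le A_3(t-1)$. By induction and \eqref{eq:iterate}, the clock ends at most at
\[
A_{2h+1}^{(f_{t+1})}(t+1)\le A_{2h+2}(t+1+f_{t+1})\le A_{2h+2}(A_{2h+3}(t-1))=A_{2h+3}(t).\qedhere
\]
\end{proof}

\subsection{Counting chords}

Let $G_s$ be the subgraph of $G$ induced by the points and the hubs of time at most $s$. Call a point \emph{active at time $s$} if it has an edge in $G$ of time at least $s$.

\begin{claim}\label{claim:active}
For every time $s$, each path in $G_s$ with at most $R$ vertices contains at most $2r$ points that are active at time $s$.
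\end{claim}

\begin{proof}
If the clock never reaches $s$, then no point is active. Otherwise, consider the calls of type $\mathbf{C2}$ that are in progress when the edges of time $s$ are added. They are $\Run(X_j,j-1,p)$ for $1\le j\le b$, where $b\le r$ and $B=X_1\supseteq\dots\supseteq X_b$. Let $t_j$ be the time of the edges added directly by the $j$-th of these calls, so that $t_b=s$. Put $X_{b+1}=\emptyset$. The following hold for each $j\le b$.
\begin{itemize}
\item[$\mathbf{D1}$] $X_j$ is $R$-separated in $G_{t_j-1}$.
\item[$\mathbf{D2}$] Every edge of $G$ with time in $[t_j,s]$ has its point in $X_j$.
\item[$\mathbf{D3}$] Every active point of $X_j\setminus X_{j+1}$ has exactly one edge in $G$ with time in $[t_j,s]$.
\end{itemize}
Only $\mathbf{D3}$ for $j<b$ needs an explanation. After time $t_j$, the set $X_j$ is partitioned among calls of the form $\Run(\,\cdot\,,j,p)$, which are executed one after another, and one of which is on $X_{j+1}$. The earlier ones ended before time $s$, so their points are not active. The later ones have not yet started.

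Let $P$ be a path in $G_s$ with at most $R$ vertices. Let $u,v\in X_j$ be points of $P$ with no point of $X_j$ between them on $P$. By $\mathbf{D1}$, some hub between $u$ and $v$ has time at least $t_j$. By $\mathbf{D2}$, its two neighbours on $P$ lie in $X_j$, so they are $u$ and $v$. Hence every point of $X_j$ on $P$, except the first and the last, has two edges with time in $[t_j,s]$. By $\mathbf{D3}$, the path contains at most two active points of $X_j\setminus X_{j+1}$. Summing over $j$ proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:construction}]
The graph $G$ is bipartite and $e(G)=rn\ge r|G|/2$. To bound its order, let $h=2rp+3$. We have $R\le A_h(h)$, $S=A_h(R)$ and $|G|\le2f_{S+2}\le A_2(S+3)\le A_h^{(2)}(S)$. By \eqref{eq:iterate},
\[
|G|\le A_h^{(4)}(h)\le A_{h+1}(h+4)<A_{h+5}(h+5).
\]
Thus $\alpha(|G|)\le2rp+8$.

Let $C$ be a cycle in $G$ of length $\ell$. It remains to show that $V(C)$ spans at most $(1+2\eta)\ell$ edges. If $\ell\le n/\sqrt{f_{S+1}}$, this follows from $\mathbf{B2}$. Otherwise $\ell\ge R$, and we let $s$ be the first time with $\ell>n/\sqrt{f_{s+1}}$.

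If $s=R+1$, there are no edges of time less than $s$. If $s>R+1$, then $\ell\le n/\sqrt{f_s}$, so by $\mathbf{B2}$ the set $V(C)$ spans at most $(1+\eta)\ell$ edges of time less than $s$.

The number of hubs of time greater than $s$ is at most
\[
2n/f_{s+1}\le2\ell/\sqrt{f_{s+1}}\le\ell/R.
\]
Deleting them from $C$ leaves at most $\ell/R$ components. Cut these into paths with at most $R$ vertices each, using at most $2\ell/R$ paths in total. These paths lie in $G_s$ and cover all points of $C$. By Claim \ref{claim:active}, at most $4r\ell/R$ points of $C$ are active at time $s$. Every point has degree $r$, so $V(C)$ spans at most $4r^2\ell/R\le\eta\ell$ edges of time at least $s$. Adding the two counts completes the proof.
\end{proof}

\begin{appendices}

\section{A random graph with many scales}

The graph below is a version of the construction of Pyber, R\"odl and Szemer\'edi \cite{PRS} in which the degrees on both sides are prescribed. The proof is a first moment calculation.

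\begin{lemma}\label{lem:host}
Let $0<\eta\le1$ and let $S>R\ge6/\eta$ be integers. Put $f_t=A_2(t)$ and $n=f_{S+2}$. Then there is a bipartite graph with parts $B$ and $H_{R+1}\cup\dots\cup H_S$, where $|B|=n$, that satisfies $\mathbf{B1}$ and $\mathbf{B2}$.
\end{lemma}

\begin{proof}
Take disjoint sets $B$ and $H_t$ of sizes $n$ and $n/f_t$. Independently for each $t$, choose a uniformly random map $B\to H_t$ whose fibres all have size $f_t$, and join each vertex of $B$ to its image. Then $\mathbf{B1}$ holds, and the graph has at most $2n$ vertices.

Fix a time $s$ and an integer $x$ with $1\le x\le n/\sqrt{f_{s+1}}$. Let $m=\lfloor(1+\eta)x\rfloor+1$, so that $x\le m\le n/2$. Exposing edges one at a time, we see that any $m$ given edges of time at most $s$ are all present with probability at most $(2f_s/n)^m$. So the probability that $\mathbf{B2}$ fails for $s$ and $x$ is at most
\[
\binom{2n}{x}\binom{x^2}{m}\left(\frac{2f_s}{n}\right)^m
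\le\left(\frac{2en}{x}\right)^x\left(\frac{2ef_sx}{n}\right)^{(1+\eta)x}
\le\left(4e^2f_s\left(\frac{2ef_s}{2^{f_s/2}}\right)^{\eta}\right)^x
\le f_s^{-x}.
\]
Here we used $2ef_sx/n\le1$, and the last step holds because $f_s\ge2^{64}$ and $1/\eta\le\log_2f_s$. Summing over $x$ and $s$, the failure probability is at most $\sum_{s>R}2/f_s<1$.
\end{proof}

\end{appendices}

\end{document}
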